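\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label={\rm(\arabic*)}, ref={\rm\arabic*}}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\sX}{\mathcal X}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ch}{\operatorname{ch}}
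\newcommand{\gr}{\operatorname{gr}}

\title[Hartshorne's conjecture in positive genus]{Families of curves over projective space, and Hartshorne's conjecture in positive genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a flat family of integral curves of genus $g\geq 1$ over $\P^n$, with smooth general member, is either a product or given by Weierstrass equations as soon as $n\geq 8g$. In particular, it has a section and its Hodge bundle splits. The bound has the right order of growth. The corresponding statement in genus $0$ is Hartshorne's conjecture on vector bundles of rank $2$. The proof rests on a splitting criterion which involves no bound on Chern classes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We work over $\C$. Hartshorne conjectured that every vector bundle of rank $2$ on $\P^n$ splits when $n\geq 7$; see \cite{Har}. This is the best known instance of a general expectation: an object of small rank over a projective space of large dimension should be given by the obvious equations, however large their degrees may be. The difficulty lies in this last clause. The Babylonian tower theorem of Barth and Van de Ven \cite{BV} does give the splitting, but only when $n$ is large compared with the Chern classes.

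Results which are uniform in the degrees are scarce. For finite morphisms, Gaffney and Lazarsfeld showed that a covering of $\P^n$ with at most $n+1$ sheets has a point of total ramification \cite{GL}, and Lazarsfeld showed that for $n\geq 4$ a smooth triple covering is cut out by one equation in a line bundle \cite{Laz}. For morphisms of relative dimension $1$, the closest earlier work known to us is that of Fujita \cite{Fuj}. While classifying polarised manifolds of $\Delta$-genus $1$, he described the families of integral hyperelliptic curves over $\P^n$ which have a smooth total space and are given with a section of normal bundle $\sO(-1)$.

Up to a twist, a vector bundle of rank $2$ on $\P^n$ is the same as a family of integral curves of genus $0$. In this paper we ask Hartshorne's question for curves of any positive genus, and we answer it. We have not found this form of the question stated in the literature. Our method does not apply in genus $0$, where the conjecture remains open.
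\bigskip

Let us describe the equations that one should expect. By a \emph{family of curves of genus $g$} we mean a flat projective morphism $f\colon X\to\P^n$ whose fibres are reduced connected curves of arithmetic genus $g$ and whose general fibre is smooth. Let $\Gamma\subset\N$ be a numerical semigroup with $g$ gaps and with minimal generators $\gamma_1,\dots,\gamma_c$. Write
\[
\C[\Gamma]:=\C[t^{\gamma_1},\dots,t^{\gamma_c}]=\C[y_1,\dots,y_c]/(B_1,\dots,B_k),
\]
where $y_i$ has weight $\gamma_i$ and the $B_j$ are minimal weighted homogeneous relations, of weights $d_j$. We say that $f$ is a \emph{Weierstrass family} of type $(\Gamma,b)$, with $b\geq1$, if it has a section $\sigma$ through the smooth locus of $f$, whose complement is the subscheme of the total space of $\bigoplus_i\sO_{\P^n}(b\gamma_i)$ defined by equations
\begin{equation}\label{eq:weierstrass}
B_j(y)+\sum_{I\cdot\gamma<d_j}a_{j,I}(x)\,y^I=0,\qquad j=1,\dots,k.
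\end{equation}
Here $a_{j,I}$ is a form of degree $b(d_j-I\cdot\gamma)$ in the coordinates $x_0,\dots,x_n$ of $\P^n$. These are the deformations of negative weight of a monomial curve, which were studied by Pinkham \cite{Pin}. For $\Gamma=\langle 2,3\rangle$ one finds the usual Weierstrass equation. For $\Gamma=\N$ one finds the split bundle $\P(\sO\oplus\sO(b))$, so Hartshorne's conjecture says that for $n\geq7$ a family of integral curves of genus $0$ is a product or a Weierstrass family.

In Section~\ref{sec:splitting} we prove a splitting criterion. It concerns a vector bundle $E$ together with a line subbundle of a tensor bundle of $E$, which we call a structure on $E$. Its \emph{depth} $\tau$ is the codimension of the most special orbit taken by the structure; see Definition~\ref{def:structure}.

\begin{theorem}[see Theorem~\ref{thm:splitting}]
Let $E$ be a vector bundle on $\P^n$ with a structure of depth $\tau$, all of whose stabilisers have solvable identity component. If $n\geq 2\tau+2$, then $E$ is a direct sum of line bundles.
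\end{theorem}

As in \cite{BV} and \cite{GL}, we look at the locus where the object is most degenerate. Solvability provides a complete flag of $E$ over this locus, and the flag forces equality in Bogomolov's inequality on the whole of $\P^n$.

In Section~\ref{sec:cones} we show that the structure then extends over the vertex of the affine cone over $\P^n$, and that its value at the vertex already occurs at a point of $\P^n$. For curves which may be reducible, this has the following consequence.

\begin{theorem}[see Theorem~\ref{thm:pluricanonical}]
Let $f\colon X\to\P^n$ be a family of Gorenstein curves of genus $g\geq2$ with $\omega_f$ relatively ample. If $n\geq 14g-12$, then $f_*\omega_f^{k}$ is a direct sum of line bundles for every $k\geq1$.
\end{theorem}

In Section~\ref{sec:weierstrass} we identify the curve at the vertex and obtain our main result. No section is assumed to exist, and nothing is assumed about the singularities of the fibres or the degree of the discriminant.

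\begin{theorem}[see Theorem~\ref{thm:main} and Corollary~\ref{cor:smooth}]\label{thm:intro}
Let $f\colon X\to\P^n$ be a family of integral curves of genus $g\geq1$. If $n\geq 8g$, then $f$ is a product or a Weierstrass family. If $X$ is smooth and $g\geq2$, then $n\geq 6g$ suffices, and the equations~\eqref{eq:weierstrass} form a complete intersection.
\end{theorem}

Curves on a K3 surface show that the theorem fails for $n=g\geq 2$; see the appendix. Thus the bound is optimal up to a constant factor. We do not determine the best constant.

\section{Vector bundles with solvable stabilisers}\label{sec:splitting}

This section is devoted to the splitting criterion. We first set up the terminology and recall three classical results. We then study the most degenerate locus of a structure and compare it with the Harder--Narasimhan filtration.

Let $G=\GL_r$, and let $W$ be a finite-dimensional rational representation of $G$. For a vector bundle $E$ of rank $r$ on $\P^n$, we denote by $\Fr(E)$ its frame bundle and by $W(E)$ the associated bundle with fibre $W$. We write $H$ for the hyperplane class and $\P(W)$ for the space of lines in $W$.

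\begin{definition}\label{def:structure}
A \emph{structure} on $E$ is a line subbundle $\sL\subset W(E)$, or equivalently a $G$-equivariant morphism $s\colon\Fr(E)\to\P(W)$. Let $V$ be the closure of the image of $s$. The frames at a point $p\in\P^n$ are mapped onto an orbit $o(p)\subset V$, and the \emph{depth} of the structure is
\[
\tau:=\dim V-\min_{p\in\P^n}\dim o(p).
\]
The structure is \emph{solvable} if the stabiliser of every point in the image of $s$ has solvable identity component.
\end{definition}

\begin{theorem}\label{thm:splitting}
If $E$ has a solvable structure of depth $\tau$ and $n\geq2\tau+2$, then $E$ is a direct sum of line bundles.
\end{theorem}

The proof is given at the end of the section. We regard $c_1$ and $\ch_2$ of a sheaf on $\P^n$ as rational numbers, and stability means slope stability.

\begin{theorem}[\textit{cf.} \cite{FH}, {\cite[Section~5]{FL}}]\label{thm:FH}
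An irreducible closed subvariety of\/ $\P^n$ of dimension greater than $n/2$ has no non-trivial finite \'etale covering.
\end{theorem}

\begin{theorem}[\textit{cf.} {\cite[Corollary~3]{BS}}]\label{thm:BS}
A stable reflexive sheaf $Q$ on $\P^n$ of rank $\rho$ and slope $\mu$ satisfies Bogomolov's inequality $2\ch_2(Q)\leq\rho\mu^2$. If equality holds, then $Q$ is locally free and projectively flat.
\end{theorem}

As $\P^n$ is simply connected, a projectively flat bundle is a sum of copies of one line bundle. So in the case of equality $Q$ has rank $1$.

\begin{theorem}[Horrocks, \textit{cf.} {\cite[Chapter~I, Theorem~2.3.2]{OSS}}]\label{thm:Horrocks}
A vector bundle on $\P^n$ splits if its restriction to some plane splits.
\end{theorem}

For the rest of the section we keep the hypotheses of Theorem~\ref{thm:splitting}.

\begin{lemma}\label{lem:stratum}
There are a point $v$ in the image of $s$ and an irreducible closed subvariety $Z\subset\P^n$ of dimension $m\geq n/2+1$ with the following property. If $B$ is the identity component of the stabiliser of $v$, then $\Fr(E)|_Z$ contains a principal $B$-bundle on which $s$ is constant with value $v$.
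\end{lemma}

\begin{proof}
Let $O$ be an orbit of the form $o(p)$ of smallest dimension, and let $v\in O$, with stabiliser $G_v$. The orbits in $\overline O\setminus O$ have smaller dimension, so they do not meet the image of $s$. Hence $s^{-1}(O)=s^{-1}(\overline O)$, and the set $Z_O:=\{p\mid o(p)=O\}$ is closed.

The fibre $s^{-1}(v)$ has dimension at least $n+r^2-\dim V$. It maps onto $Z_O$, with fibres of dimension $\dim G_v=r^2-\dim O$. Therefore $Z_O$ has an irreducible component $Z$ of dimension
\[
m\geq n-\dim V+\dim O=n-\tau\geq n/2+1.
\]
We give $Z$ the reduced structure. The morphism $\Fr(E)|_Z\to O\simeq G/G_v$ defines a reduction $P\to Z$ of the structure group to $G_v$. The finite \'etale covering $P/B\to Z$ has a section by Theorem~\ref{thm:FH}, and this section gives the reduction to $B$.
\end{proof}

For a line bundle $L$ on $Z$ we set $a(L):=(L\cdot H^{m-1})/H^m$. The next lemma is a numerical form of Barth's theorem, valid for arbitrarily singular $Z$. It adapts the use of the self-intersection formula in Hartshorne's proof of that theorem \cite{Har}.

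\begin{lemma}\label{lem:barth}
Every line bundle $L$ on $Z$ satisfies $L^2\cdot H^{m-2}=a(L)^2\,H^m$.
\end{lemma}

\begin{proof}
Let $\delta$ be the diagonal embedding of $\P^n$, and let $\delta^!\colon A_*(Z\times Z)\to A_{*-n}(Z)$ be the refined Gysin map. It commutes with Chern classes; see \cite[Proposition~6.3]{Ful}. The two pullbacks of $L$ to $Z\times Z$ agree on the diagonal, so
\[
\delta^!\big((c_1(L)^2\cap[Z])\times[Z]\big)=\delta^!\big((c_1(L)\cap[Z])\times(c_1(L)\cap[Z])\big).
\]
Both classes have dimension $2m-n-2\geq0$. Pushing them forward to $\P^n$ and taking degrees, we get $(L^2\cdot H^{m-2})\,H^m=(L\cdot H^{m-1})^2$ by B\'ezout's theorem.
\end{proof}

The group $B$ is connected and solvable, so it preserves a complete flag in $\C^r$. Thus $E|_Z$ has a filtration by subbundles
\begin{equation}\label{eq:flag}
0=F_0\subset F_1\subset\dots\subset F_r=E|_Z,\qquad L_i:=F_i/F_{i-1},
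\end{equation}
where each $L_i$ is the line bundle associated with a character $\chi_i$ of $B$. We set $a_i:=a(L_i)$. We also fix the normalisation $h\colon C\to Z$ of a general linear section of $Z$ of dimension $1$. This curve is irreducible by Bertini's theorem, and $\deg h^*L=a(L)\deg h^*H$ for every line bundle $L$ on $Z$.

Theorem~\ref{thm:splitting} is contained in the following more precise statement.

\begin{proposition}\label{prop:splitting}
The $a_i$ are integers, and $E\simeq\bigoplus_i\sO(a_i)$.
\end{proposition}

\begin{proof}
Restricting to $Z$ and using Lemma~\ref{lem:barth}, we find
\begin{equation}\label{eq:chern}
c_1(E)=\sum a_i,\qquad 2\ch_2(E)=\sum a_i^2.
\end{equation}
Let $a'_1\geq\dots\geq a'_r$ be the $a_i$ in decreasing order. Refine the Harder--Narasimhan filtration of $E$ to a filtration $E_\bullet$ whose quotients $Q_j$ are torsion-free and stable. Let $\mu_1\geq\dots\geq\mu_r$ be their slopes, each repeated according to the rank.

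We claim that
\begin{equation}\label{eq:major}
S_k:=\sum_{i\leq k}(a'_i-\mu_i)\geq0\qquad\text{for }1\leq k\leq r.
\end{equation}
Suppose first that $k$ is the rank of some $E_j$, and let $d=c_1(E_j)=\mu_1+\dots+\mu_k$. The inclusion of $E_j$ gives a non-zero section of $(\bigwedge^kE)(-d)$. For general $\phi\in\PGL_{n+1}$, its pullback by $\phi\circ h$ is non-zero. By semicontinuity in $\phi$, the bundle $h^*(\bigwedge^kE)(-d)$ also has a non-zero section. Now $h^*\bigwedge^kE$ is filtered by products of $k$ distinct $h^*L_i$, so $d\leq a'_1+\dots+a'_k$. Between two consecutive ranks $S_k$ is a concave function of $k$, and the claim follows.

We have $S_r=0$ by~\eqref{eq:chern}. Summation by parts then gives
\[
\sum a_i^2-\sum\mu_i^2=\sum(a'_i-\mu_i)^2+2\sum_{k<r}(\mu_k-\mu_{k+1})S_k\geq\sum(a_i'-\mu_i)^2.
\]
On the other hand, $\ch_2(Q_j^{\vee\vee})-\ch_2(Q_j)$ is the degree of the codimension $2$ cycle of $Q_j^{\vee\vee}/Q_j$. Thus~\eqref{eq:chern} and Theorem~\ref{thm:BS} give
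\[
\sum a_i^2=\sum_j2\ch_2(Q_j)\leq\sum_j2\ch_2(Q_j^{\vee\vee})\leq\sum\mu_i^2.
\]
Hence all these inequalities are equalities. It follows that $\mu_i=a'_i$ for all $i$, that every $Q_j^{\vee\vee}$ is a line bundle, and that $Q_j=Q_j^{\vee\vee}$ outside a closed set of codimension at least $3$. On a general plane, $E$ is therefore an iterated extension of the line bundles $\sO(a'_i)$, and so it is their direct sum. We conclude by Theorem~\ref{thm:Horrocks}.
\end{proof}

\section{On families which are cones}\label{sec:cones}

A split bundle extends over the vertex of the affine cone over $\P^n$. In Section~\ref{ssec:vertex} we prove that a solvable structure extends with it, without degenerating any further. In Section~\ref{ssec:curves} we apply this to the Hilbert points of a family of curves.

\subsection{The value at the vertex}\label{ssec:vertex}

We keep the hypotheses and notation of Section~\ref{sec:splitting}, and we fix an isomorphism $E\simeq\bigoplus\sO(a_i)$. It trivialises the pullback of $E$ to $\A^{n+1}\setminus\{0\}$. Consider the one-parameter subgroup $\theta(\lambda)=\operatorname{diag}(\lambda^{a_1},\dots,\lambda^{a_r})$ of $G$, with weight spaces $W_k\subset W$. Then $W(E)=\bigoplus_kW_k\otimes\sO(k)$.

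Write $\sL\simeq\sO(e)$. Its inclusion in $W(E)$ is given by a polynomial map $w\colon\A^{n+1}\to W$, whose component in $W_k$ is homogeneous of degree $k-e$. This map does not vanish outside the origin, and
\begin{equation}\label{eq:equivariance}
w(\lambda x)=\lambda^{-e}\theta(\lambda)\,w(x).
\end{equation}

\begin{proposition}\label{prop:vertex}
The vector $w(0)$ is non-zero, and its class in $\P(W)$ lies in the orbit of $v$.
\end{proposition}

\begin{proof}
Choose $x\neq0$ lying over a point $p$ of $h(C)$. We identify $E_p$ with $\C^r$ through $x$, set $w:=w(x)$, and denote again by $F_\bullet$ the fibre at $p$ of the flag~\eqref{eq:flag}. We shall prove that $w(0)\in G\cdot w$ by comparing $\theta$ with a one-parameter subgroup which fixes the line $\C w$.

The choice of a $B$-frame at $p$ identifies $B$ with a subgroup of $G$ which preserves $F_\bullet$ and $\C w$. Let $T$ be a maximal torus of $B$. The groups $T$ and $B$ have the same characters, and these are generated by the $\chi_i$ because $T$ acts faithfully on $\C^r$. If $L_\chi$ is the line bundle on $Z$ associated with a character $\chi$, the homomorphism $\chi\mapsto a(L_\chi)$ takes integer values by Proposition~\ref{prop:splitting}. So it is given by a one-parameter subgroup $\nu$ of $T$. By construction, $\nu$ acts on $F_i/F_{i-1}$ with weight $a_i$, and it acts on $w$ with weight $a(\sL|_Z)=e$.

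Next, let $E^{\geq k}:=\bigoplus_{a_i\geq k}\sO(a_i)$. The flag~\eqref{eq:flag} induces a filtration of $h^*E^{\geq k}$ whose quotients are subsheaves of the $h^*L_i$. The number of non-zero quotients is the rank of $E^{\geq k}$. Comparing degrees, we see that they are exactly the line bundles $h^*L_i$ with $a_i\geq k$. So $\C^r$ has a basis $\epsilon_1,\dots,\epsilon_r$ with $\epsilon_i\in F_i\cap E_p^{\geq a_i}$. Define $\theta'$ by $\theta'(\lambda)\epsilon_i=\lambda^{a_i}\epsilon_i$.

The subgroups $\theta$ and $\theta'$ split the same filtration $E_p^{\geq\bullet}$. Hence $\theta'=q\theta q^{-1}$ for an element $q\in G$ such that $\theta(\lambda)q\theta(\lambda)^{-1}\to1$ as $\lambda\to0$. The subgroups $\theta'$ and $\nu$ both preserve $F_\bullet$ and act in the same way on its quotients. Hence $\theta'=u\nu u^{-1}$ for some $u$ in the unipotent radical $U$ of the stabiliser of $F_\bullet$. From~\eqref{eq:equivariance} we obtain
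\begin{equation}\label{eq:limit}
\lim_{\lambda\to0}\lambda^{-e}\nu(\lambda)\,u^{-1}w=u^{-1}q\,w(0).
\end{equation}
In particular, all the $\nu$-weights of $u^{-1}w$ are at least $e$.

The group $U$ is the product of its root subgroups, taken in any order. We can thus write $u^{-1}=u_+u_-$, where $u_+$ involves only roots which are non-negative on $\nu$ and $u_-$ only roots which are negative on $\nu$. As $u_+^{-1}$ does not lower weights, all the weights of $u_-w$ are at least $e$. But all the weights of $u_-w-w$ are smaller than $e$. Therefore $u_-w=w$. The limit in~\eqref{eq:limit} is then $u_0w$, where $u_0=\lim_{\lambda\to0}\nu(\lambda)u_+\nu(\lambda)^{-1}\in U$. We conclude that $w(0)=q^{-1}uu_0w$.
\end{proof}

\subsection{Families of curves}\label{ssec:curves}

Let $\Gm$ act on $\A^{n+1}$ by scalar multiplication.

\begin{definition}\label{def:cone}
A family of curves $f\colon X\to\P^n$ is a \emph{cone} if there are a linear action of $\Gm$ on some $\P^{r-1}$ and an invariant closed subscheme $\sX\subset\P^{r-1}\times\A^{n+1}$, flat over $\A^{n+1}$, such that
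\begin{enumerate}
\item the restriction of $\sX$ to $\A^{n+1}\setminus\{0\}$ is equivariantly isomorphic to the pullback of $X$;
\item the central fibre $C_0$ spans $\P^{r-1}$ and is isomorphic to a fibre of $f$.
\end{enumerate}
\end{definition}

Positivity of the genus enters through the following observation.

\begin{lemma}\label{lem:aut}
Let $Y\subset\P^{r-1}$ be a reduced connected non-degenerate curve of arithmetic genus $g\geq1$ with $\kappa$ irreducible components. The identity component of its stabiliser in $\PGL_r$ is solvable, of dimension at most $2\kappa$.
\end{lemma}

\begin{proof}
If a projective transformation fixes $Y$ pointwise, then $Y$ lies in one of its eigenspaces by connectedness, and the transformation is the identity. So the group in question acts faithfully on the normalisation of $Y$. Being connected and linear, it preserves every component and acts trivially on those of positive genus. Since $Y\not\simeq\P^1$, every rational component contains a point lying over a singular point of $Y$, and this point is fixed. Hence the group embeds in a product of at most $\kappa$ copies of the affine group of the line.
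\end{proof}

\begin{proposition}\label{prop:cone}
A family $f\colon X\to\P^n$ of curves of genus $g\geq1$ is a cone in each of the following cases:
\begin{enumerate}
\item\label{c:1} the fibres are integral and $n\geq8g$;
\item\label{c:2} the fibres are integral and Gorenstein, $g\geq2$, and $n\geq6g$;
\item\label{c:3} the fibres are Gorenstein, $\omega_f$ is relatively ample, and $n\geq14g-12$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be a high power of a relatively ample line bundle, which we take to be $\omega_f$ in cases~\eqref{c:2} and~\eqref{c:3}. Then $E:=f_*L$ is a vector bundle of some rank $r$, and every frame of $E$ embeds the corresponding fibre in $\P^{r-1}$ by a complete non-special linear system. Choose $d$ so large that the equations of degree $d$ embed the relevant Hilbert scheme in a Grassmannian. The equations of degree $d$ of the fibres form a subbundle of $\Sym^dE$, of some rank $l$. Its determinant is a structure on $E$ for the representation $W=\bigwedge^l\Sym^d\C^r$, and the morphism $s$ sends a frame to the Hilbert point of the embedded curve. This structure is solvable by Lemma~\ref{lem:aut}.

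The general point of $V$ is a smooth curve. Smooth curves of genus $g$ with a line bundle of given positive degree depend on $4g-3$ moduli. Hence $\dim V\leq r^2-1+4g-3$, and $\dim V\leq r^2-1+3g-3$ if $L$ is a power of $\omega_f$. By Lemma~\ref{lem:aut}, the orbit of a fibre with $\kappa$ components has dimension at least $r^2-1-2\kappa$. We have $\kappa=1$ in the first two cases and $\kappa\leq2g-2$ in the third. Thus the depth is at most $4g-1$, $3g-1$, and $7g-7$, respectively, and $n\geq2\tau+2$ in all three cases.

By Propositions~\ref{prop:splitting} and~\ref{prop:vertex}, the map $x\mapsto[w(x)]$ is a morphism from $\A^{n+1}$ to the Hilbert scheme. It defines a flat family $\sX\subset\P^{r-1}\times\A^{n+1}$ whose central fibre is projectively equivalent to a fibre of $f$. Outside the origin, $\sX$ is the pullback of $X$, and $\Gm$ acts on it through a diagonal action on $\P^{r-1}$. By flatness $\sX$ is the closure of this open part, so it is invariant.
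\end{proof}

Recall that a $\Gm$-equivariant vector bundle on $\A^{n+1}$ corresponds to a finitely generated graded projective module over $\C[x]:=\C[x_0,\dots,x_n]$. Such a module is free, so the bundle which it induces on $\P^n$ splits.

\begin{theorem}\label{thm:pluricanonical}
Let $f\colon X\to\P^n$ be a family of Gorenstein curves of genus $g\geq2$ with $\omega_f$ relatively ample. If $n\geq14g-12$, then $f_*\omega_f^k$ is a direct sum of line bundles for every $k\geq1$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:cone} the family is a cone. Every fibre of $\sX$, including the central one, is isomorphic to a fibre of $f$. Hence $\omega_{\sX/\A^{n+1}}$ is an equivariant line bundle, and its $k$th power has the same number of sections on all fibres. Its direct image is then an equivariant vector bundle on $\A^{n+1}$, which induces $f_*\omega_f^k$ on $\P^n$.
\end{proof}

\section{Families of integral curves have Weierstrass equations}\label{sec:weierstrass}

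We can now prove Theorem~\ref{thm:intro}. By the results of Section~\ref{sec:cones}, it remains to understand the curve at the vertex of a cone. Once we know that it is a monomial curve, the equations are obtained as in Pinkham's work \cite[Section~13]{Pin}; we include the argument.

\begin{theorem}\label{thm:main}
Let $f\colon X\to\P^n$ be a family of integral curves of genus $g\geq1$. Assume that $n\geq8g$, or that $g\geq2$, the fibres are Gorenstein, and $n\geq6g$. Then either $X\simeq Y\times\P^n$ over $\P^n$ for a smooth curve $Y$, or $f$ is a Weierstrass family of some type $(\Gamma,b)$. In the second case,
\begin{enumerate}
\item\label{m:1} some fibre of $f$ is the completion of\/ $\Spec\C[\Gamma]$ by one smooth point;
\item\label{m:2} on every fibre, the Weierstrass semigroup at the section $\sigma$ is $\Gamma$;
\item\label{m:3} $R^1f_*\sO_X\simeq\bigoplus_{\ell\in\N\setminus\Gamma}\sO(-b\ell)$.
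\end{enumerate}
\end{theorem}

By Proposition~\ref{prop:cone} the family $f$ is a cone. We fix $\sX$ and $C_0$ as in Definition~\ref{def:cone}. A function $\varphi$ on an invariant open set has \emph{degree} $d$ if $\varphi(\lambda\cdot y)=\lambda^d\varphi(y)$; thus the $x_i$ have degree $1$. The main point is the following.

\begin{proposition}\label{prop:monomial}
Suppose that $\Gm$ acts non-trivially on $C_0$. Then $C_0$ has a smooth fixed point $q$ such that $C_0\setminus\{q\}=\Spec\C[\Gamma]$, where $\Gamma$ has $g$ gaps and $t$ has degree $b>0$. Moreover, $\sX\to\A^{n+1}$ has an equivariant section through $q$.
\end{proposition}

Let us first see how this implies the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\Gm$ acts trivially on $C_0$, then it acts trivially on $\P^{r-1}$. The morphism from $\A^{n+1}$ to the Hilbert scheme is then invariant, hence constant, and $f$ is a product.

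Otherwise we apply Proposition~\ref{prop:monomial}, which gives~\eqref{m:1}. The locus where the section meets the smooth locus of $\sX\to\A^{n+1}$ is an invariant open neighbourhood of the origin, so it is all of $\A^{n+1}$. The image of the section is thus a relative Cartier divisor $D$, and it is ample because the fibres are integral. It descends to a section $\sigma$ of $f$. We have $\sX\setminus D=\Spec R$, with
\[
R=\bigcup_{k\geq 2g-1}H^0(\sX,\sO(kD)).
\]
A line bundle of degree at least $2g-1$ on an integral curve of genus $g$ has no $H^1$. So each term of the union is a graded free $\C[x]$-module, and its reduction modulo $(x)$ is $H^0(C_0,\sO(kq))$. Consequently $R$ is flat over $\C[x]$ and non-negatively graded, and $R/(x)R=\C[\Gamma]$.

Lift $t^{\gamma_i}$ to an element $y_i\in R$ of degree $b\gamma_i$. By the graded Nakayama lemma, the map $\C[x,y]\to R$ is surjective. By flatness its kernel reduces modulo $(x)$ to the ideal $(B_1,\dots,B_k)$, and it is generated by homogeneous lifts of the $B_j$. These lifts have the form~\eqref{eq:weierstrass}. Removing the central fibre and dividing by $\Gm$, we see that $f$ is a Weierstrass family.

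The conormal bundle of $D$ is an equivariant line bundle on $\A^{n+1}$, whose fibre at $q$ is spanned by $t^{-1}$. So it has a generator of degree $-b$. If $\varphi\in R$ has degree $d$ and a pole of order $k$ along $D$, its leading coefficient is then a non-zero form of degree $d-bk$. It follows that for $\gamma\in\Gamma$, a homogeneous lift of $t^\gamma$ has a pole of order exactly $\gamma$, with constant leading coefficient. Hence the Weierstrass semigroup of every fibre contains $\Gamma$. Both semigroups have $g$ gaps, which proves~\eqref{m:2}.

Finally, $H^1(\sX,\sO_\sX)$ is a graded free module with reduction $H^1(C_0,\sO_{C_0})=\C[t]/\C[\Gamma]$. Its generators have degrees $b\ell$, where $\ell$ runs over the gaps, which proves~\eqref{m:3}.
\end{proof}

\begin{corollary}\label{cor:smooth}
Let $f\colon X\to\P^n$ be a family of integral curves of genus $g\geq2$, with $X$ smooth and $n\geq6g$. If $f$ is not a product, then it is a Weierstrass family defined by $c-1$ equations in a sum of $c$ line bundles, and $(2g-2)\sigma$ is a canonical divisor on every smooth fibre.
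\end{corollary}

\begin{proof}
The fibres of $f$ are local complete intersections, so Theorem~\ref{thm:main} applies. By its item~\eqref{m:1}, the graded ring $\C[\Gamma]$ is a complete intersection, that is, $k=c-1$. In particular it is Gorenstein, so $\Gamma$ is symmetric by \cite{Kun} and $2g-1$ is a gap. By item~\eqref{m:2}, the divisor $(2g-2)\sigma$ then has $g$ independent sections on every fibre.
\end{proof}

To prove Proposition~\ref{prop:monomial} we have to exclude that $C_0$ is singular at both of its fixed points. The next lemma shows that a singularity whose functions have negative degrees persists in all the fibres.

\begin{lemma}\label{lem:persist}
Let $R$ be a $\mathbb Z$-graded $\C[s]$-algebra in which $s$ is a non-zero-divisor of degree $1$. Suppose that $R/sR\simeq\C[\Gamma']$ for a numerical semigroup $\Gamma'$, the variable having negative degree. Then the image of $R_{<0}$ in $A:=R/(s-1)R$ is a maximal ideal $\mathfrak m$. If $\dim\mathfrak m/\mathfrak m^2\leq1$, then $\Gamma'=\N$.
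\end{lemma}

\begin{proof}
Every homogeneous piece $R_d$ injects into $A$. Let $A^k$ be the image of $R_{-k}$. These subspaces form a decreasing multiplicative filtration, with
\[
A^k/A^{k+1}=R_{-k}/sR_{-k-1}=(R/sR)_{-k}.
\]
As $R/sR$ vanishes in positive degrees, $A^0=A$. Thus $\mathfrak m=A^1$ is an ideal with quotient $\C$, and $\gr A\simeq\C[\Gamma']$.

Suppose that $y\in\mathfrak m$ spans $\mathfrak m/\mathfrak m^2$. Then $A=\C[y]+\mathfrak m^k=\C[y]+A^k$ for all $k$. As $\gr A\neq\C$, the element $y$ has a non-zero initial form. As $\gr A$ is a domain, it is spanned by the powers of this form. So $\C[\Gamma']$ is a polynomial ring, and $\Gamma'=\N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:monomial}]
The normalisation of the integral curve $C_0$ is $\P^1$, and we can choose on it a coordinate $t$ of degree $b>0$. Let $p$ and $q$ be the images in $C_0$ of $0$ and $\infty$. They are the only fixed points, and $C_0$ is smooth elsewhere. Choose a homogeneous coordinate $z$ on $\P^{r-1}$ which is an eigenvector for $\Gm$ and does not vanish at $q$. Its zero set on $C_0$ is finite, invariant and non-empty. Hence $p\neq q$, and this zero set is $\{p\}$.

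The coordinate rings of $C_0\setminus\{q\}$ and $C_0\setminus\{p\}$ are therefore graded subalgebras of finite codimension in $\C[t]$ and $\C[t^{-1}]$. In other words, they are semigroup algebras $\C[\Gamma]$ and $\C[\Gamma']$.

Let $R$ be the graded coordinate ring of the affine open set $\{z\neq0\}\subset\sX$. It is flat over $\C[x]$, and $R/(x)R=\C[\Gamma']$. For every $x\neq0$, Lemma~\ref{lem:persist} applies to the restriction of $R$ to the line $s\mapsto sx$. It gives a point of the fibre $\sX_x$ at which all of $R_{<0}$ vanishes. If we choose $x$ so that $\sX_x$ is smooth, it also gives $\Gamma'=\N$. So $C_0$ is smooth at $q$, and $\Gamma$ has $g$ gaps.

Let $J\subset R$ be the ideal generated by $R_{<0}$. The algebra $R/J$ is non-negatively graded, and its reduction modulo $(x)$ is $\C$. By the graded Nakayama lemma, $\C[x]\to R/J$ is surjective. Thus $\Spec R/J\to\A^{n+1}$ is a closed immersion. We have just seen that it is surjective, so it is an isomorphism. Its inverse is the required section.
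\end{proof}

\appendix
\section*{Appendix. Examples}

We collect three examples which delimit Theorem~\ref{thm:main}. They are not used in the proofs.

\subsection*{Hyperelliptic curves}
For every $n$ and $b\geq1$, the equation
\[
y_2^2=y_1^{2g+1}+a_1(x)y_1^{2g}+\dots+a_{2g+1}(x),\qquad\deg a_i=2bi,
\]
with general forms $a_i$, defines after completion at infinity a Weierstrass family of type $(\langle2,2g+1\rangle,b)$. Its fibres are integral because the right-hand side has odd degree in $y_1$, and its total space is smooth by Bertini's theorem. So non-trivial families exist over every $\P^n$, and their Chern classes are unbounded.

\subsection*{Curves on a K3 surface}
Let $S$ be a K3 surface whose Picard group is generated by an ample line bundle $L$ with $L^2=2g-2\geq2$. The linear system $|L|\simeq\P^g$ has no base point, and all its members are integral. The universal curve $X\to\P^g$ has a smooth total space, since $X$ is a $\P^{g-1}$-bundle over $S$. It has no section: every morphism $\P^g\to S$ is constant, so a section would give a base point of $|L|$. Thus the conclusion of Theorem~\ref{thm:main} fails for $n=g$. We do not know whether it holds for all $n>g$ when $X$ is smooth.

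\subsection*{Curves of genus $0$}
For a $\P^1$-bundle all the fibres are isomorphic, so the locus $Z$ of Lemma~\ref{lem:stratum} is the whole of $\P^n$. The automorphism group $\PGL_2$ is not solvable, and the flag~\eqref{eq:flag} is not available. Producing it amounts to Hartshorne's conjecture.

\end{document}
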